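\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bx}{\mathbf{x}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[pair correlations, triple correlations, hitting time]{Exponential mixing, slow decay of triple correlations and short hitting time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite $\nu$ we construct a volume preserving $C^\nu$ diffeomorphism $F$ of a compact manifold which is exponentially mixing, and three smooth observables of zero mean such that
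\begin{equation*}
\int \varphi_0\cdot\varphi_1\circ F^N\cdot\varphi_2\circ F^{2N}\,d\mu\geq cN^{-32}
\end{equation*}
for infinitely many $N$. So exponential mixing does not imply exponential mixing of all orders. This answers a question of Dolgopyat, Kanigowski and Rodriguez Hertz.

The same map violates the logarithm law for the time needed to visit three small balls with a prescribed delay, although it obeys this law for one or two balls.

The example is a skew product whose fibre is an arithmetic quotient of $\SL_2(\C)\times\SL_2(\C)$. Its pair correlations are small because of an exact cancellation, which comes from the absence of small Laplace eigenvalues on this quotient.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $F$ be a diffeomorphism of a compact manifold $M$ of dimension $d$, preserving the normalized volume $\mu$. Most results on the way typical orbits approach small targets are deduced from a quantitative form of independence. Three notions will concern us.

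\begin{itemize}
\item Pair correlations. One bounds $\int\varphi\cdot\varphi'\circ F^n\,d\mu$ for Lipschitz observables of zero mean. If the decay is faster than any power, the time needed to enter a ball of radius $r$ is $r^{-d+o(1)}$ almost surely (\cite{G}). This is the logarithm law. Galatolo and Peterlongo \cite{GP} showed that it can fail in a smooth mixing system, and that polynomial decay keeps the exponent finite. Polynomial decay does not force the exponent to be $d$ (\cite{GRS}).

\item Higher order correlations. The map is \emph{exponentially mixing of order $q$} if there are $C,c>0$ such that
\begin{equation}\label{mem}
\Big|\int\prod_{j=1}^q\varphi_j\circ F^{t_j}\,d\mu-\prod_{j=1}^q\int\varphi_j\,d\mu\Big|\leq Ce^{-c\min_{i\neq j}|t_i-t_j|}\prod_{j=1}^q\|\varphi_j\|_{\Lip}
\end{equation}
for all Lipschitz $\varphi_j$ and all integers $t_j$. Exponential mixing is the case $q=2$. Exponential mixing of all orders is a standard hypothesis for multiple logarithm laws and the Poisson law for hitting times (\cite{DFL}), and for other limit theorems (\cite{AL,BG}).

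\item Joint hitting time. One asks the orbit to visit $q$ given balls of radius $r$ one after the other, with a delay $N$ between consecutive visits. If (\ref{mem}) holds and $N=(\log r)^2$, this first happens after a time $r^{-qd+o(1)}$, as for independent trials (see Proposition \ref{prop:hit}).
\end{itemize}

It is a basic question whether the first kind of information already contains the other two. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that an exponentially mixing $C^{1+\alpha}$ diffeomorphism preserving a smooth measure is Bernoulli, hence mixing of all orders. Their proof gives no rate, and they asked whether exponential mixing implies exponential mixing of all orders (\cite[\S 1.2]{DKRH}; see also Problem 5.2 in the arXiv version of \cite{DDKN}). This is a quantitative form of Rokhlin's multiple mixing problem. The qualitative problem has a negative answer for $\Z^2$-actions (\cite{L}), while the recent preprint \cite{O} gives a positive answer for a single transformation. Exponential mixing of all orders is known for large classes of partially hyperbolic and homogeneous systems (\cite{BEG,D,GS}), and polynomial rates pass to all orders for a class of parabolic flows (\cite{KR}).

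We show that in general the rate does not pass even from order two to order three (see Theorems \ref{thm:pair} and \ref{thm:triple}).

\bigskip\noindent\textbf{Theorem A.} \textit{There is a compact connected manifold $M$ of dimension $16$ which carries, for every integer $\nu\geq2$, a volume preserving $C^\nu$ diffeomorphism $F$ with the following properties. The map $F$ is exponentially mixing. There are $\varphi_0,\varphi_1,\varphi_2\in C^\infty(M)$ of zero mean and $c>0$ such that}
\begin{equation*}
\int\varphi_0\cdot\varphi_1\circ F^N\cdot\varphi_2\circ F^{2N}\,d\mu\geq cN^{-32}\qquad\textit{for infinitely many }N.
\end{equation*}

\bigskip Thus the triple correlations do not even decay superpolynomially. We have not tried to optimize the dimension or the exponent. The construction needs $\nu$ to be finite, and we leave the question open for $C^\infty$ maps.

The defect can be seen in hitting times. For $\mathbf y=(\mathbf y_0,\dots,\mathbf y_{q-1})\in M^q$ put
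\begin{equation*}
\tau^N_r(\bx,\mathbf y)=\min\{t\geq1: F^{t+jN}\bx\in B_r(\mathbf y_j)\text{ for }0\leq j<q\}.
\end{equation*}

\noindent\textbf{Theorem B.} \textit{For the map of Theorem A there are delays $N_k\to\infty$ and targets $\mathbf y^{(k)}\in M^3$ such that, with $r_k=e^{-\sqrt{N_k}}$,}
\begin{equation*}
\limsup_{k\to\infty}\frac{\log\tau^{N_k}_{r_k}(\bx,\mathbf y^{(k)})}{-\log r_k}\leq 3d-1\qquad\textit{for almost every }\bx .
\end{equation*}
\textit{For $q=1,2$ and any targets in $M^q$, the same ratio tends to $qd$ almost everywhere.}\bigskip

The map is a skew product $F(x,y)=(Tx,g(x)y)$ over a hyperbolic torus automorphism. The fibre is $G/\Gamma$, where $G=\SL_2(\C)\times\SL_2(\C)$ and $\Gamma$ is an irreducible lattice. Most of the time $g$ is close to a fixed, strongly hyperbolic diagonal element. On rare occasions, whose probability is a power of $1/n$, it exchanges the expanded and contracted directions in one factor so precisely that the product retraces its last $n$ steps. Exchanging Oseledets directions is the idea of Ma\~n\'e and Bochi (\cite{B}). It was carried out for smooth cocycles over rotations by Wang and You \cite{WY}, building on the induction of Young \cite{Y}, and for H\"older cocycles over shifts by Bocker and Viana \cite{BV}.

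Since $\Gamma$ is irreducible, retracing in one factor creates no correlation. We combine eight exchanges, timed so that the two factors come back together only between two instants $0$ and $2N$. The product between these instants can be prescribed as a function of the base point at time $N$. An observable placed at time $N$ detects this function. A pair correlation sees only its average, and the next result lets us make the average vanish (see Theorem \ref{thm:exact}).

\bigskip\noindent\textbf{Theorem C.} \textit{There are an irreducible cocompact lattice $\Gamma<G$ and a probability measure $\rho$ on $G$, with $\int\|g\|\,d\rho<\infty$, such that for every $y\in G/\Gamma$ the image of $\rho$ under $g\mapsto gy$ is exactly the Haar measure.}\bigskip

This is an arithmetical property of $\Gamma$. We obtain it from the Stark--Odlyzko positivity method (\cite{Od,P}), applied to a Rankin--Selberg $L$-function as in the work of Miller \cite{Mi}.

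Section \ref{sec:basic} contains two general facts on correlations. Section \ref{sec:arith} describes the fibre and proves Theorem C. In section \ref{sec:events} we choose the rare events in the base, and in section \ref{sec:cocycle} we build $g$. Theorems A and B are proved in section \ref{sec:decay}. The computation with the $L$-function is in the Appendix.

\section{Correlations and joint hitting time: basic facts}\label{sec:basic}

The letters $C,c$ denote positive constants which may change from line to line. The Lipschitz norm includes the supremum norm. The Lebesgue measure of a subset $E$ of a torus is $|E|$.

The first fact is the usual second moment argument (compare \cite{G} and \cite[Section 6]{GP}).

\begin{proposition}\label{prop:hit}
Let $F$ be an exponentially mixing $C^1$ diffeomorphism. Let $N_k$ be an increasing sequence of integers, $r_k=e^{-\sqrt{N_k}}$, $\mathbf y^{(k)}\in M^q$, and
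\begin{equation*}
A_k(r)=\bigcap_{0\leq j<q}F^{-jN_k}B_r(\mathbf y^{(k)}_j),\qquad R_k(\bx)=\frac{\log\tau^{N_k}_{r_k}(\bx,\mathbf y^{(k)})}{-\log r_k}.
\end{equation*}
If $\mu(A_k(r_k/2))\geq r_k^{D+o(1)}$, then $\limsup R_k\leq D$ almost everywhere. If $q=1$, or if $F$ is exponentially mixing of order $q$, then $R_k\to qd$ almost everywhere.
\end{proposition}

\begin{proof}
We drop the index $k$. A product of bump functions composed with the maps $F^{jN}$ gives a function $f$ with $1_{A(r/2)}\leq f\leq1_{A(r)}$ and $\|f\|_{\Lip}\leq e^{CN}$. The covariance of $f$ and $f\circ F^t$ is at most $\int f$, and also at most $Ce^{2CN-c|t|}$. As $\int f\geq e^{-o(N)}$, the variance of $\sum_{t=1}^Jf\circ F^t$ is at most $CJN\int f$. For $J=\lceil N^3/\int f\rceil$, Chebyshev's inequality gives $\mu\{\tau>J\}\leq CN^{-2}$. The first claim follows from the Borel--Cantelli lemma.

For the second, apply (\ref{mem}) to bump functions with Lipschitz norm $O(1/r)=e^{o(N)}$. It shows that $\mu(A(r/2))$ and $\mu(A(r))$ are comparable to $r^{qd}$. This gives the upper bound. It also gives $\mu\{\tau\leq r^{-qd+\epsilon}\}\leq Cr^\epsilon$, which is summable in $k$.
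\end{proof}

From now on $T=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ acts on $\T^2$, and diagonally on $\T^4=\T^2\times\T^2$. It is symmetric, with eigenvalues $\Lambda^{\pm1}$, where $e^{0.9}<\Lambda<e$. Since the eigendirections have quadratic irrational slopes, the stable and unstable components of any $\xi\in\Z^2\setminus\{0\}$ have length at least $c/|\xi|$.

\begin{lemma}\label{lem:mix}
Let $\Theta$ be a Lipschitz function on $(\T^2)^q$. Suppose that $t_q\geq t_j+\Delta$ for all $j<q$, or that $t_q\leq t_j-\Delta$ for all $j<q$, where $\Delta>0$. If in $\int\Theta(T^{t_1}z,\dots,T^{t_q}z)\,dz$ we replace $T^{t_q}z$ by an independent uniform variable, the integral changes by at most $C_q\Lambda^{-\Delta/2}\|\Theta\|_{\Lip}$. The same holds on $\T^4$.
\end{lemma}

\begin{proof}
By Jackson's theorem, $\Theta$ is uniformly within $C_q\|\Theta\|_{\Lip}/D$ of a trigonometric polynomial with frequencies $|\xi_j|\leq D$. Suppose $\sum T^{t_j}\xi_j=0$ and $\xi_q\neq0$. Comparing unstable components (stable ones in the second case) gives $c\Lambda^\Delta/D\leq qD$. This is impossible if $D$ is a small multiple of $\Lambda^{\Delta/2}$, and then the replacement does not change the integral of the polynomial.
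\end{proof}

\section{An arithmetic manifold and exact equidistribution}\label{sec:arith}

For $g=(g^{(1)},g^{(2)})\in G$ let $\|g\|$ be the larger of the two operator norms.

The field $\mathbb F=\mathbb Q(e^{2\pi i/5})$ has two complex places and discriminant $125$. Let $\mathcal D$ be the quaternion algebra over $\mathbb F$ ramified exactly at the prime of norm $5$ and at one prime of norm $11$, and let $\mathcal O$ be a maximal order. The elements of $\mathcal D^\times/\mathbb F^\times$ which lie in the image of $\mathcal O_v^\times$ at every finite place $v$ form an irreducible cocompact lattice in $\mathrm{PGL}_2(\C)^2$. Let $\Gamma$ be its preimage in $G$. Then $Y=G/\Gamma$ is a compact connected manifold of dimension $12$. We give it the Haar probability $dy$ and the distance induced by a right invariant metric on $G$, so that
\begin{equation}\label{lip}
\dist(gy,gy')\leq C\|g\|^2\dist(y,y'),\qquad \dist(gy,g'y)\leq C\|g\|\,\|g-g'\|.
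\end{equation}

The space $L^2_0(Y)$ of functions of zero mean is a direct sum of nontrivial irreducible representations $\pi_1\otimes\pi_2$ of $G$. By the Jacquet--Langlands correspondence (\cite{JL}), each of them is the archimedean part of a cuspidal representation $\pi$ of $\mathrm{PGL}_2$ over $\mathbb F$. At the two ramified primes $\pi$ is an unramified twist of the Steinberg representation, and at the other primes it is unramified.

By the bound of Gelbart and Jacquet \cite{GJ} towards the Ramanujan conjecture, the restriction of $L^2_0(Y)$ to each factor of $G$ is isolated from the trivial representation. This implies decay of matrix coefficients for smooth functions (\cite[Corollary 3.5]{KM}). After mollification we get
\begin{equation}\label{decay}
\Big|\int\varphi(y)\varphi'(gy)\,dy\Big|\leq C\|g\|^{-c}\|\varphi\|_{\Lip}\|\varphi'\|_{\Lip}
\end{equation}
for all $g\in G$ and all Lipschitz $\varphi,\varphi'$ of zero mean. Note that one large factor of $g$ is enough.

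If $\pi_i$ has an $\SU(2)$-fixed vector, write its Laplace eigenvalue on hyperbolic $3$-space as $1+\omega_i^2$, where $\omega_i>0$ or $\omega_i\in\sqrt{-1}\,[0,1]$. The corresponding spherical function, at distance $t$ from the origin, is $\sin(\omega_it)/(\omega_i\sinh t)$. The following is proved in the Appendix.

\begin{proposition}\label{prop:small}
If $\pi_1\otimes\pi_2\subset L^2_0(Y)$ has an $\SU(2)^2$-fixed vector, then at least one of $\omega_1,\omega_2$ is real and positive.
\end{proposition}

This condition is necessary for Theorem C, because spherical functions with imaginary parameter are positive. We now show that it is sufficient.

\begin{theorem}\label{thm:exact}
There is an $\SU(2)$-bi-invariant probability $\rho_0$ on $\SL_2(\C)$, of full support and with $\int\|g\|\,d\rho_0<\infty$, such that $\rho=\rho_0\otimes\rho_0$ satisfies
\begin{equation*}
\int_G\varphi(gy)\,d\rho(g)=\int_Y\varphi\qquad\text{for all }\varphi\in C(Y),\ y\in Y.
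\end{equation*}
\end{theorem}

\begin{proof}
Let $S$ be the set of the numbers $\max(\Re\omega_1,\Re\omega_2)$, taken over the spherical components of $L^2_0(Y)$. By Proposition \ref{prop:small}, $S\subset(0,\infty)$. By Weyl's law, $\#(S\cap[0,A])$ is finite and grows at most polynomially in $A$.

A bi-invariant probability $\rho_0$ is determined by the law of the distance $t=2\log\|g\|$. It annihilates the non spherical irreducible representations. On a spherical one it acts as the projection on the fixed vector, multiplied by
\begin{equation*}
\hat\rho_0(\omega)=\int\frac{\sin\omega t}{\omega\sinh t}\,d\rho_0 .
\end{equation*}
So it is enough to make $\hat\rho_0$ vanish on $S$. Then $\rho$ annihilates $L_0^2(Y)$, and the identity holds for every $y$ by continuity.

Put $P(\omega)=\pi\omega^2/\sinh(\pi\omega/2)$. Differentiating the Fourier integral of $\cosh^{-2}t$ gives
\begin{equation*}
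f(t):=\frac{2\sinh t}{\cosh^3t}=\frac1{2\pi i}\int_\R P(\omega)e^{i\omega t}\,d\omega .
\end{equation*}
Define
\begin{equation*}
B_A(\omega)=\prod_{s\in S,\ s>A}\frac{\cosh(s/2)-\cosh(\omega/2)}{\cosh(s/2)+\cosh(\omega/2)},\qquad
f_A(t)=\frac1{2\pi i}\int_\R P(\omega)B_A(\omega)e^{i\omega t}\,d\omega .
\end{equation*}
In the strip $|\Im\omega|<\pi$ we have $\Re\cosh(\omega/2)>0$. Hence $B_A$ is holomorphic there, $|B_A|\leq1$, and $B_A\to1$ pointwise as $A\to\infty$. The function $f_A$ is real and odd. Moving the contour across the pole at $2i$, we get
\begin{equation*}
f_A(t)=8B_A(2i)e^{-2t}+\frac1{2\pi i}\int_{\R+3i}P(\omega)B_A(\omega)e^{i\omega t}\,d\omega ,
\end{equation*}
and the same formula holds for $f$ with $1$ in place of $B_A$. By dominated convergence, $e^{2t}|f_A-f|\to0$ and $|f_A'-f'|\to0$ uniformly on $t\geq0$. Since $f(t)\geq c\min(t,e^{-2t})$, we can fix $A$ so that $f/2\leq f_A\leq2f$ on $(0,\infty)$.

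Let $\rho_1$ be the bi-invariant probability for which $t$ has density proportional to $f_A(t)\sinh t$. It has full support, and $\int e^{t/2}d\rho_1<\infty$. By Fourier inversion $\hat\rho_1(\omega)$ is a constant multiple of $P(\omega)B_A(\omega)/\omega$, which vanishes on $S\cap(A,\infty)$. For each of the finitely many $s\in S\cap(0,A]$, the bi-invariant probability carried by $t=\pi/s$ has a transform vanishing at $s$. Let $\rho_0$ be the convolution of these measures with $\rho_1$.
\end{proof}

This proves Theorem C. Next we need to know that $\rho_0$ is not concentrated near hyperplanes. An affine function of the four entries of a matrix is called \emph{normalized} if the largest modulus of its five coefficients is $1$.

\begin{lemma}\label{lem:ball}
Under $\rho_0$ each entry $g_{ab}$ has uniformly distributed argument, and $\rho_0\{|g_{ab}|\leq\epsilon\}\leq C\epsilon$. For every normalized affine function $f$ we have $\rho_0\{|f|\leq\epsilon\}\leq C\epsilon^c$.
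\end{lemma}

\begin{proof}
By left invariance, $g_{ab}$ is the product of the length of the $b$-th column, which is at least $1/\|g\|$, and an independent variable uniform in the unit disc. So the first probability is at most $\int\min(1,\epsilon^2\|g\|^2)\,d\rho_0\leq C\epsilon$.

Now multiply $g$ on the left and on the right by independent uniform diagonal elements of $\SU(2)$. Then $f$ becomes a trigonometric polynomial in two angles, with frequencies $(0,0)$ and $(\pm1,\pm1)$. Its coefficients are the five terms of $f(g)$. Outside a set of $g$ of measure $C\sqrt\epsilon$, one of them has modulus at least $\sqrt\epsilon$. A quadratic polynomial with a coefficient of modulus $1$ is smaller than $\delta$ on a subset of the unit circle of measure $O(\sqrt\delta)$. Applying this in each angle gives the claim.
\end{proof}

We realize $\rho$ as the law of a function on the torus. For $w\in\C^3$ let
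\begin{equation*}
\Phi_0(w)=\begin{pmatrix}e^{w_1}&-(1+e^{w_1+w_3})e^{-w_2}\\ e^{w_2}&-e^{w_3}\end{pmatrix},\qquad\Phi=\Phi_0\times\Phi_0:\C^6\to G.
\end{equation*}
The map $\Phi$ is injective on $\{|\Im w_j|<\pi\text{ for all }j\}$, and the image of this set has full $\rho$-measure. Let $\tilde\rho$ be the corresponding measure on $\C^6=\R^{12}$.

Divide $[0,1)$ into intervals, one for each unit lattice cube, whose lengths are the $\tilde\rho$-measures of the cubes. Subdivide them in the same way according to the dyadic subcubes. In the limit we get a map $w:[0,1)\to\C^6$ with law $\tilde\rho$, which sends the interval of each dyadic cube into the closure of that cube. For $\kappa=(\kappa_1,\kappa_2)\in\T^2$ put
\begin{equation*}
\Psi(\kappa)=\Phi(w(\kappa_1)).
\end{equation*}

\begin{lemma}\label{lem:key}
For every large $L$ there is a smooth map $w_L$ from the circle to
\begin{equation*}
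\Omega_L=\{|\Re w_j|\leq\log L,\ |\Im w_j|\leq\pi-1/L\text{ for all }j\},
\end{equation*}
with $\|w_L\|_{C^j}\leq C_jL^{Cj}$ for $j\geq 1$, such that $\Psi_L(\kappa)=\Phi(w_L(\kappa_1))$ has these properties:
\begin{enumerate}
\item $\|\Psi_L\|\leq CL^3$ and $\|\Psi_L\|_{C^1}\leq L^C$;
\item $\|\Psi_L-\Psi\|\leq L^{-20}$ outside a set of measure $C/L$;
\item $|\{\kappa:|f(\Psi_L^{(i)}(\kappa))|\leq1/L\}|\leq CL^{-c}$ for $i=1,2$ and every normalized affine $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:ball} and Markov's inequality, $\tilde\rho(\Omega_{L/2})\geq1-C/L$. Consider the dyadic cubes of a fixed side comparable to $L^{-24}$ which lie in $\Omega_L$. They cover $\Omega_{L/2}$, and there are at most $L^{300}$ of them. On the interval of each such cube replace $w$ by the centre of the cube, and elsewhere replace it by $0$. Mollify this step function at scale $L^{-302}$. The values stay in the convex set $\Omega_L$, and they change only on a set of measure $O(L^{-2})$. On $\Omega_L$ the map $\Phi$ and its derivative are $O(L^3)$. This gives (1) and (2). Property (3) follows from (2) and Lemma \ref{lem:ball}.
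\end{proof}

\section{Rare events for a torus automorphism}\label{sec:events}

Fix integers $R\geq10^6$ and $K\geq10R$, and a large integer $n_1$. Put $n_k=K^{k-1}n_1$ and $n_0=0$. We use the following two lists of numbers, one for each factor of $G$:
\begin{equation*}
\begin{array}{c|c|c}
\text{factor}&(q_0,q_1,q_2,q_3,q_4)&(p_1,p_2,p_3,p_4)\\ \hline
1&(0,2,4,12,24)&(1,3,8,18)\\
2&(0,8,10,12,22)&(4,9,11,17)
\end{array}
\end{equation*}
Here $p_j$ is the midpoint of $[q_{j-1},q_j]$. We put $d_j=q_j-p_j\in[1,6]$. The sums $q_a+q_b$ with $a<b$ form the sets
\begin{equation}\label{sums}
\{2,4,6,12,14,16,24,26,28,36\},\qquad\{8,10,12,18,20,22,30,32,34\}.
\end{equation}
Their only common element is $12$, and in both factors it arises only as $q_0+q_3$.

\begin{definition}
Let $\psi^i_k:\T^2\to[0,1]$, for $k\geq1$ and $i=0,1,2$, be smooth functions with supports $E^i_k$. The orbit of $z$ has an \emph{event} of level $k$ and type $i$ at time $t$ if $T^tz\in E^i_k$. An event of type $i\in\{1,2\}$ has one \emph{turning time}, namely $t$, in the factor $i$. An event of type $0$ has the four turning times $t+p_jn_k$ in each factor.
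\end{definition}

Events of type $0$ will produce the triple correlations. The others make it possible to do so by $C^\nu$-small perturbations.

\begin{proposition}\label{prop:events}
If $n_1$ is large enough, there are functions $\psi^i_k$ as above and an infinite set $\cK$ of levels, whose gaps tend to infinity and whose minimum is as large as we wish, such that $\psi^0_k=0$ for $k\notin\cK$ and the following hold on every orbit.
\begin{enumerate}
\item $\|\psi^i_k\|_{C^\nu}\leq C_\nu e^{4\nu Rn_k}$ for every $\nu$.
\item Distinct events of level $k$ are more than $Rn_k/2$ apart.
\item If $t$ is a turning time of level $k\geq2$ in the factor $i$, then $\psi^i_{k-1}(T^tz)=1$.
\item Give an event of level $j$ the weight $n_j$. The events of level at most $k$ in a time interval of length $m$ have total weight at most $40(m/R+n_k)$.
\item If there is an event of type $0$ and level $k$ at time $0$, then no event of level $j<k$ is within $50n_j$ of the times $0$ and $12n_k$.
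\end{enumerate}
Moreover, for $k\in\cK$,
\begin{equation}\label{meas}
|\{\psi^0_k=1\}|\geq\tfrac14n_k^{-32},\qquad|E^0_k\setminus\{\psi^0_k=1\}|\leq e^{-n_k}.
\end{equation}
\end{proposition}

\begin{proof}
In this proof $C$ and $c$ are absolute constants.

\emph{Step 1: slowly recurrent points.} Let $b_j=n_j^{-2}$ and $f=\sum_jn_j1_{B_{5b_j}(0)}$. The indicator of a disc of radius $b$ has Sobolev norm $O(b^{3/4})$ in $H^{1/4}$. So $\|f\|_{H^{1/4}}\leq C$, and $\int f\leq Cn_1^{-3}$. Let $\mathcal G=-\mathcal G$ be the set of $z$ such that
\begin{equation}\label{good}
\sum_{0<|t|\leq Rn_k}\big(f(T^tz-z)+f(T^tz+z)\big)<n_k\qquad\text{for all }k\geq1.
\end{equation}
The maps $T^t\pm I$ preserve Lebesgue measure. Hence the mean of this sum is at most $CRn_kn_1^{-3}\leq n_k/2$.

To bound its variance, split it into four sums according to the sign $\pm$ and the sign of $t$. Suppose $0<t\leq t'$ and $(T^t\pm I)\xi=(T^{t'}\pm I)\xi'$ with $\xi,\xi'\in\Z^2\setminus\{0\}$. Comparing unstable components gives $|\xi||\xi'|\geq c\Lambda^{t'-t}$. By Parseval and Cauchy--Schwarz, the covariance of the terms $t$ and $t'$ is at most $C\Lambda^{-(t'-t)/4}$. Negative times are similar. So the variance is at most $CRn_k$, and the $k$-th condition fails on a set of measure at most $CR/n_k$.

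For large $n_1$ we thus have $|\mathcal G|>1/2$. Choose a density point $z_*$ of $\mathcal G$ with $\dist(z_*,-z_*)>1/10$.

\emph{Step 2: definition of the functions.} Put $\varrho_k=e^{-2Rn_k}$ and
\begin{gather*}
Z^1_k=\mathcal G\cap B_{b_k}(z_*),\qquad Z^2_k=-Z^1_k,\\
U_j=B_{3b_j}(z_*)\cup B_{3b_j}(-z_*),\qquad V_k=\sum_{j\leq k}n_j1_{U_j}.
\end{gather*}
Two points at distance at most $4\varrho_k$ stay within $4e^{-Rn_k}\leq b_{k+1}$ of each other for $|t|\leq Rn_k$. So (\ref{good}) gives, for $k'\in\{k-1,k\}$, $k'\geq 1$, and for every $z$ within $\varrho_{k'}$ of $Z^1_k\cup Z^2_k$,
\begin{equation}\label{near}
\sum_{0<|t|\leq Rn_{k'}}V_k(T^tz)<n_{k'} .
\end{equation}

Let $\cK$ be the set of all sufficiently large squares. For $k\in\cK$ let $Z^0_k$ be the set of $z$ such that:
\begin{itemize}
\item[(a)] for each factor $i$ and each of its numbers $p_j$, the point $T^{p_jn_k}z$ is within $\varrho_{k-1}/2$ of $Z^i_k$;
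\item[(b)] the sum of $V_k(T^tz)$ over all $|t|\leq Rn_k$ other than these eight times is less than $n_k$;
\item[(c)] $T^tz\notin U_j$ whenever $j<k$ and $t$ is within $100n_j$ of $0$ or of $12n_k$.
\end{itemize}

Take a square grid of mesh between $\varrho_k/2$ and $\varrho_k$, and the union of the squares which meet the closed $\varrho_k$-neighbourhood of $Z^i_k$. Let $\psi^i_k$ be the indicator of the $\varrho_k^2$-neighbourhood of this union, mollified at scale $\varrho_k^2$. Then $\psi^i_k=1$ within $\varrho_k$ of $Z^i_k$, and $E^i_k$ lies within $4\varrho_k$ of $Z^i_k$. Property (1) holds. The set $E^i_k\setminus\{\psi^i_k=1\}$ lies within $2\varrho_k^2$ of the grid lines, so its measure is $O(\varrho_k)$. This is the second part of (\ref{meas}).

\emph{Step 3: properties (2)--(5).} At a turning time of level $k\geq2$ in the factor $i$, the orbit is within $\varrho_{k-1}$ of $Z^i_k\subset Z^i_{k-1}$. This gives (3). Also, at a turning time of any level $j$ the orbit is within $2b_j$ of $z_*$ (first factor) or of $-z_*$ (second factor).

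Suppose the orbit of $z$ has an event $e$ of level $k$ and type $i$ at time $0$, and take $z'\in Z^i_k$ within $4\varrho_k$ of $z$. If $|t|\leq Rn_k$ is a turning time of level $j\leq k$ for $z$, then $T^tz'\in U_j$. With (c), this proves (5). By (\ref{near}) or (b), the sum of $V_k(T^tz')$ over those $|t|\leq Rn_k$ which are not turning times of $e$ is less than $n_k$. Consequently every turning time of level $k$ in this range is a turning time of $e$. Two events of level $k$ within $Rn_k/2$ of each other therefore have the same turning times, in the same factors, and they coincide. This is (2).

To prove (4), mark each event by its first turning time. By (2), each time marks at most one event of each level. By the bound just used, and since $V_k\leq2n_k$, the events of level at most $k$ marked within $Rn_k/2$ of the mark of $e$ have total weight at most $n_k+8\cdot2n_k=17n_k$.

Now consider the events counted in (4). Select one of the highest level, say $j$, discard all those marked within $Rn_j/2$ of its mark, and repeat with the remaining ones. The intervals of radius $Rn_j/4$ around the selected marks are disjoint. They lie in an interval of length $m+n_k+Rn_k/2$. So the total weight is at most $17\big(2(m+n_k)/R+n_k\big)\leq40(m/R+n_k)$.

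\emph{Step 4: the measure of $Z^0_k$.} For large $k$ we have $|Z^1_k|\geq b_k^2$. Apply Lemma \ref{lem:mix} repeatedly to the product of the eight functions
\begin{equation*}
\max\big(0,\,1-2\dist(\cdot,Z^i_k)/\varrho_{k-1}\big).
\end{equation*}
The times are at least $n_k$ apart, and the Lipschitz norm is $O(e^{n_k/5})$. So (a) holds on a set of measure at least $b_k^{16}/2$.

Let $j\leq k$, and let $t$ be at distance more than $Rn_{k-1}$ from the eight times. Lemma \ref{lem:mix}, applied to Lipschitz majorants of $1_{U_k}$ and $1_{U_j}$, shows that (a) and $T^tz\in U_j$ hold together on a set of measure at most $Cb_k^{16}b_j^2$. Thus, conditionally on (a), the probability that $T^tz\in U_j$ is at most $Cb_j^2$.

It follows that (c) fails with conditional probability at most $C\sum n_jb_j^2\leq Cn_1^{-3}$. In the sum (b), the times within $Rn_{k-1}$ of the eight times contribute less than $8n_{k-1}<n_k/2$, by (\ref{near}). The other times contribute at most $CRn_kn_1^{-3}$ in conditional mean. By Markov's inequality, $|Z^0_k|\geq b_k^{16}/4$ if $n_1$ is large.
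\end{proof}

\section{Construction of the cocycle}\label{sec:cocycle}

We write $x=(z,\kappa)\in\T^4$. Events always refer to the orbit of $z$.

The constants are chosen in the following order. The numbers $\eta,\varepsilon>0$ are small and do not depend on $\nu$. Then we take $R\geq10^8/\eta$, $K\geq10R$, and the objects of Proposition \ref{prop:events}. Finally $\lambda$ is large in terms of all these and of $\nu$.

We work in one factor $i$ and omit it from the notation. Put
\begin{gather*}
a(t)=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u^+(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad u^-(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\\
\cN=\begin{pmatrix}-1&-1\\1&1\end{pmatrix},\qquad Q(\delta)=I+(1-\delta)\cN=\begin{pmatrix}\delta&\delta-1\\1-\delta&2-\delta\end{pmatrix}.
\end{gather*}
Thus $Q(1)=I$, while $Q(0)$ sends the first axis to the second. Define $\theta_0=\lambda$ and
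\begin{equation*}
\theta_k=\theta_{k-1}-\lambda n_k(\psi^i_k+\psi^i_k\circ T)-\tfrac12q_4\lambda n_k(\psi^0_k+\psi^0_k\circ T).
\end{equation*}
These functions depend only on $z$. The $k$-th approximation to $g$ will be smoothly cohomologous to $a(\theta_k)$.

When a level $k$ is fixed we write
\begin{equation*}
n=n_k,\qquad\ell=\lambda n,\qquad L=e^{\varepsilon n},\qquad\sigma(s,t)=-\sigma(t,s)=\sum_{s\leq j<t}\theta_{k-1}(T^jz)\quad(s\leq t).
\end{equation*}
By Proposition \ref{prop:events}(4), for every $z$,
\begin{equation}\label{drift}
0\leq\lambda(t-s)-\sigma(s,t)\leq960\,\lambda\big((t-s)/R+n_{k-1}\big).
\end{equation}
The right side is at most $\eta\ell$ when $t-s\leq10^4n$. The constants implied in $O(\eta)$ below are absolute.

We write $f=O_*(A)$ if $\|f\|_{C^\nu}\leq(\lambda e^n)^CA$, with $C$ independent of $k$ and $\lambda$. For large $\lambda$ the factor $(\lambda e^n)^C$ is less than $e^{\ell/K}$, for all $k$. These bounds can be multiplied, and they survive composition with $T^t$ for $|t|\leq100n$. The functions $\psi^i_k$, and $\sigma(s,t)$ for $|s|,|t|\leq100n$, are $O_*(1)$. If $f=O_*(1)$ and $\Re f\leq A$, then $e^f=O_*(e^A)$.

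\subsection*{The matrices at the turning times}
Consider an event of level $k$ and type $i$ or $0$ at time $0$. Let $\psi$ be the value at $z$ of the corresponding function $\psi^i_k$ or $\psi^0_k$. Let $p_1n,\dots,p_Jn$ be its turning times in the factor $i$. We first define functions $\beta_1,\dots,\beta_J$ of $x$ with constant sum $-q\ell$.

For type $i$ we have $J=1$ and $p_1=0$, and we take $q=2$, $\beta_1=-2\ell$.

For type $0$ we have $J=4$, and we take $q=q_4$. Put
\begin{equation*}
\alpha_1=\sigma(0,p_1n),\qquad\alpha_{j+1}=\sigma(p_jn,p_{j+1}n)-\alpha_j,\qquad\gamma=\sigma(p_3n,12n)-\alpha_3 .
\end{equation*}
By (\ref{drift}), $\alpha_j=(d_j+O(\eta))\ell$ and $\gamma=O(\eta)\ell$. Let $w_1,w_2,w_3$ be the components of $w_L$ belonging to the factor $i$, evaluated at the first coordinate of $T^{6n}\kappa$. Define
\begin{align*}
\log\zeta_1&=\operatorname{Log}(1+e^{w_2+\gamma})-w_3-\gamma,&\log\zeta_2&=w_2+\gamma-\log\zeta_1,\\
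\log\zeta_3&=w_1-w_2-2\gamma,&\log\zeta_4&=2\textstyle\sum_j\alpha_j-q\ell-w_1+\gamma,
\end{align*}
and $\beta_j=\log\zeta_j-2\alpha_j$. Since $|\Im w_2|\leq\pi-1/L$ and $\gamma$ is real, the principal logarithm is defined, and $|1+e^{w_2+\gamma}|\geq c(1+|e^{w_2+\gamma}|)/L$. Hence $\beta_j=O_*(1)$ and $\log|\zeta_j|=O(\eta)\ell$.

For both types put $l_1=0$ and
\begin{equation}\label{rec}
\delta_j=\frac{e^{\psi\beta_j}+l_j}{1+l_j},\qquad l_{j+1}=e^{-2\sigma(p_jn,p_{j+1}n)}\big((1+l_j)e^{-\psi\beta_j}-1\big).
\end{equation}
For type $0$ we have $\Re\beta_j=-(2d_j+O(\eta))\ell$ and $p_{j+1}-p_j=d_j+d_{j+1}$. So by induction $l_j=O_*(e^{-\ell})$ and $\delta_j=O_*(1)$, whatever the value of $\psi$. The same is clear for type $i$.

The meaning of (\ref{rec}) is that $Q(\delta_j)$ maps the vector $(1,l_j)$ to a vector with first coordinate $e^{\psi\beta_j}$, which $a(\sigma(p_jn,p_{j+1}n))$ then maps to a multiple of $(1,l_{j+1})$. Therefore the matrix
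\begin{equation*}
\Pi=a(\sigma(p_Jn,50n))\,Q(\delta_J)\,a(\sigma(p_{J-1}n,p_Jn))\cdots Q(\delta_1)\,a(\sigma(-50n,p_1n))
\end{equation*}
has $\Pi_{11}=\exp(\sigma(-50n,50n)-q\ell\psi)$. With $b^+=\Pi_{12}/\Pi_{11}$ and $b^-=\Pi_{21}/\Pi_{11}$ we get
\begin{equation}\label{clean}
u^-(-b^-)\,\Pi\,u^+(-b^+)=a\big(\sigma(-50n,50n)-q\ell\psi\big).
\end{equation}
Without its two outer factors, $\Pi$ is $O_*(e^{17\ell})$ and the inverse of its upper left entry is $O_*(e^{25\ell})$. The two outer values of $\sigma$ exceed $31\ell$. Hence
\begin{equation}\label{bsmall}
b^\pm=O_*(e^{-20\ell}).
\end{equation}

\subsection*{The induction}
Define $S_k:\T^4\to\SL_2(\C)$ as follows. For each event as above let
\begin{equation*}
S_k(T^{-50n}x)=u^+(-b^+),\qquad S_k(T^{p_jn}x)=Q(\delta_j),\qquad S_k(T^{50n}x)=u^-(-b^-).
\end{equation*}
At all other points let $S_k=I$. The windows $[-50n,50n]$ of distinct events of level $k$ are disjoint, so there is no conflict.

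By (\ref{clean}), the cocycles $a(\theta_{k-1})S_k$ and $a(\theta_k)$ have the same product over each window. For $|t|\leq50n$ let $H_k(T^tx)$ be the product of the first cocycle over the times in $[-50n,t)$, multiplied on the right by the inverse of the product of the second over the same times. Outside the windows let $H_k=I$. Then
\begin{equation}\label{cob}
a(\theta_{k-1})\,S_k=(H_k\circ T)\,a(\theta_k)\,H_k^{-1}.
\end{equation}
The explicit formulas for the values of $S_k$ and $H_k$ in the window of an event are smooth in $x$ on the whole torus, and they give $I$ where $\psi=0$. So $S_k$ and $H_k$ are smooth. We have $H_k=O_*(e^{202\ell})$. If $k\notin\cK$, then $H_k$ depends only on $z$.

Finally put $h_0=I$, $h_k=H_1H_2\cdots H_k$ and
\begin{equation}\label{gk}
g_k=(h_k\circ T)\,a(\theta_k)\,h_k^{-1}=(h_{k-1}\circ T)\,a(\theta_{k-1})S_k\,h_{k-1}^{-1}.
\end{equation}
By induction, for large $\lambda$,
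\begin{equation}\label{hk}
\|h_k^{\pm1}\|_{C^\nu}\leq e^{210\lambda n_k}.
\end{equation}

\begin{proposition}\label{prop:conv}
For large $\lambda$ the sequence $g_k$ converges in $C^\nu$ to a map $g$, and $\|g_k\|,\|g\|\leq e^{2\lambda}$ everywhere. If $z\notin E^i_k$, then $\|g(x)-g_k(x)\|\leq Ce^{2\lambda-\lambda n_{k+1}}$ in the factor $i$.
\end{proposition}

\begin{proof}
We claim that
\begin{equation}\label{seed}
h_k\,\cN\,h_k^{-1}=e^{-2\lambda(n_1+\dots+n_k)}\cN\qquad\text{wherever }\psi^i_k=1.
\end{equation}
At such a point $\delta_1=e^{-2\ell}$ and $b^+=e^{-2\sigma}(1-e^{2\ell})$, where $\sigma=\sigma(-50n,0)$. The sum of $\theta_k$ over $[-50n,0)$ is $\sigma-\ell$. So
\begin{equation*}
H_k(x)=a(\sigma)\,u^+(-b^+)\,a(\ell-\sigma)=\begin{pmatrix}e^\ell&e^\ell-e^{-\ell}\\0&e^{-\ell}\end{pmatrix},
\end{equation*}
and one checks that $H_k\cN H_k^{-1}=e^{-2\ell}\cN$. The claim follows by induction, using Proposition \ref{prop:events}(3).

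By (\ref{gk}), $g_{k-1}^{-1}g_k-I=h_{k-1}(S_k-I)h_{k-1}^{-1}$. Let $k\geq2$. At the ends of the windows this has $C^\nu$ norm at most $e^{-\lambda n_k}$, by (\ref{bsmall}) and (\ref{hk}). At the turning times, by Proposition \ref{prop:events}(3) and (\ref{seed}), it equals
\begin{equation*}
e^{-2\lambda(n_1+\dots+n_{k-1})}(1-\delta_j)\cN=O_*(e^{-2\lambda n_{k-1}}),
\end{equation*}
and its $C^\nu$ norm is at most $e^{-\lambda n_{k-1}}$. This proves convergence. Since $g_1=a(\lambda)S_1$ and $\|S_1\|\leq3$, it also proves the uniform bound. If $z\notin E^i_k$, then $0$ is not a turning time of level $k+1$ in the factor $i$, and the last assertion follows.
\end{proof}

Doing this in both factors we obtain a $C^\nu$ map $g:\T^4\to G$. Our example is
\begin{equation*}
M=\T^4\times Y,\qquad F(x,y)=(Tx,g(x)y).
\end{equation*}
It is a $C^\nu$ diffeomorphism and it preserves $d\mu=dx\,dy$.

\subsection*{The product along an event of type $0$}
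Put $W(v)=\left(\begin{smallmatrix}v&-1\\1&0\end{smallmatrix}\right)$, $v_1=\zeta_1$, and $v_j=\zeta_j+1/\zeta_{j-1}$ for $j=2,3,4$. For $1\leq a\leq b\leq4$ we have
\begin{equation}\label{cont}
W(v_b)\cdots W(v_a)=\begin{pmatrix}\Delta_{a,b}&-\Delta_{a+1,b}\\ \Delta_{a,b-1}&*\end{pmatrix},
\end{equation}
where $\Delta_{a,a-1}=1$, $\Delta_{a,a}=v_a$ and $\Delta_{a,b}=v_b\Delta_{a,b-1}-\Delta_{a,b-2}$ are the continuants.

\begin{lemma}\label{lem:block}
Fix $z$ with $\psi^0_k(z)=1$. Then for all $\kappa$,
\begin{gather}
a(\alpha_j)Q(\delta_j)a(\alpha_j)=W(v_j)+O(e^{-(2-O(\eta))\ell}),\qquad|v_j|\leq e^{O(\eta)\ell},\label{block}\\
a(\gamma)W(v_3)W(v_2)W(v_1)=\Psi_L^{(i)}(T^{6n}\kappa).\label{hol}
\end{gather}
For $\kappa$ outside a set of measure $CL^{-c}$, all the $\Delta_{a,b}$ have modulus at least $e^{-O(\eta)\ell}$.
\end{lemma}

\begin{proof}
With $\psi=1$, the recursion (\ref{rec}) reads
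\begin{equation*}
e^{2\alpha_{j+1}}l_{j+1}=\frac{1+l_j}{\zeta_j}-e^{-2\alpha_j},\qquad e^{2\alpha_j}\delta_j=\frac{\zeta_j+e^{2\alpha_j}l_j}{1+l_j}.
\end{equation*}
So $l_j$, $\delta_j$ and $e^{2\alpha_j}\delta_j-v_j$ are all $O(e^{-(2-O(\eta))\ell})$. This gives (\ref{block}).

Write $W(v_3)W(v_2)W(v_1)=\left(\begin{smallmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D\end{smallmatrix}\right)$. Then
\begin{equation*}
\mathsf A=\zeta_1\zeta_2\zeta_3=e^{w_1-\gamma},\qquad\mathsf C=\zeta_1\zeta_2=e^{w_2+\gamma},\qquad\mathsf D=-\frac{1+\mathsf C}{\zeta_1}=-e^{w_3+\gamma}.
\end{equation*}
The determinant is $1$, so (\ref{hol}) follows.

The number $\mathsf E=\zeta_1\zeta_2\zeta_3\zeta_4=\exp(2\sum\alpha_j-q\ell)$ does not depend on $\kappa$. The continuants are
\begin{gather*}
\Delta_{1,2}=\mathsf C,\quad\Delta_{1,3}=\mathsf A,\quad\Delta_{1,4}=\mathsf E,\quad\Delta_{2,2}=-\mathsf D,\quad\Delta_{2,3}=-\mathsf B,\\
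\Delta_{1,1}=-\frac{1+\mathsf C}{\mathsf D},\qquad\Delta_{3,3}=\frac{\mathsf B-1}{\mathsf D},\qquad\Delta_{4,4}=\frac{\mathsf E+\mathsf C}{\mathsf A},\\
\Delta_{2,4}=\frac{1-\mathsf E\mathsf B}{\mathsf A},\qquad\Delta_{3,4}=\frac{\mathsf E\mathsf B-\mathsf C-\mathsf E-1}{\mathsf A\mathsf D}.
\end{gather*}
The denominators have modulus $e^{O(\eta)\ell}$. By (\ref{hol}), each numerator is an affine function of the entries of $\Psi_L^{(i)}(T^{6n}\kappa)$. Its coefficients depend only on $z$, and one of them has modulus at least $e^{-O(\eta)\ell}$. Since $L\leq e^{\eta\ell}$, Lemma \ref{lem:key}(3) completes the proof.
\end{proof}

\section{Decay of correlations and short hitting time}\label{sec:decay}

Write $g^{[m]}(x)=g(T^{m-1}x)\cdots g(x)$. We first show that this product is large, except in one explicit situation. In this section the constants may depend on all the parameters, but the exponents in bounds of the form $L^C$ do not.

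\begin{proposition}\label{prop:dich}
Let $m$ be large, and let $k$ be the level with $10^4n_{k-1}<m\leq10^4n_k$. For each $z$ outside a set of measure $Cne^{-n}$, one of the following holds.
\begin{itemize}
\item[(i)] $\|g^{[m]}(z,\kappa)\|\geq cL$ for $\kappa$ outside a set of measure $CL^{-c}$.
\item[(ii)] There is $t_0$ with $\psi^0_k(T^{t_0}z)=1$ and $5n\leq t_0+6n\leq m-5n$, and there are maps $A,A':\T^2\to G$ of $C^1$ norm at most $CL^5$, such that for all $\kappa$
\begin{equation}\label{return}
g^{[m]}(z,\kappa)=A(T^m\kappa)\,\big(\Psi_L(T^{t_0+6n}\kappa)+O(e^{-\ell})\big)\,A'(\kappa).
\end{equation}
\end{itemize}
If $m=12n$ and $\psi^0_k(z)=1$, then (\ref{return}) holds with $t_0=0$ and $A=A'=I$.
\end{proposition}

\begin{proof}
In each factor let $X$ be the product of $a(\theta_{k-1})S_k$ over the times in $[0,m)$. Suppose there is no event of level $k$ and type $i$ in $[0,m)$. Then Proposition \ref{prop:conv} gives $\|g^{[m]}-g_k^{[m]}\|\leq Cme^{2\lambda m-K\ell}$ in the factor $i$. So in that factor
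\begin{equation}\label{reduce}
g^{[m]}(x)=h_{k-1}(T^mx)\,X\,h_{k-1}(x)^{-1}+O(e^{-K\ell/2}).
\end{equation}

\emph{Case 1: in some factor there is no turning time of level $k$ in $[0,m)$.} In that factor (\ref{reduce}) holds. The interval contains at most one time at which $S_k\neq I$, and there $S_k$ is triangular and unipotent. Hence $X_{11}=e^{\sigma(0,m)}$. By (\ref{drift}),
\begin{equation*}
\sigma(0,m)-420\lambda n_{k-1}\geq\lambda m/2\geq n .
\end{equation*}
So (\ref{hk}) and (\ref{reduce}) give (i).

In the remaining cases both factors have turning times of level $k$ in $[0,m)$. By Proposition \ref{prop:events}(2) they all belong to one event, of type $0$, at a time $t_0$, and (\ref{reduce}) holds in both factors. By (\ref{meas}), after excluding a set of $z$ of measure $Cne^{-n}$, we have $\psi^0_k(T^{t_0}z)=1$.

We compute $\sigma,\alpha_j,v_j$ at the point $T^{t_0}x$, and put $s=-t_0$, $t=m-t_0$. In a given factor let $p_an,\dots,p_bn$ be the turning times in $[s,t)$. If we omit the unipotent factors at the times $\pm50n$, then by (\ref{block}) the product $X$ becomes
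\begin{equation}\label{shape}
a(u')\big(W(v_b)\cdots W(v_a)+O(e^{-3\ell/2})\big)a(u),
\end{equation}
where
\begin{align*}
u&=\sigma(s,p_an)-\alpha_a=\lambda(q_{a-1}n-s)+O(\eta)\ell,\\
u'&=\sigma(p_bn,t)-\alpha_b=\lambda(t-q_bn)+O(\eta)\ell .
\end{align*}
Both $u$ and $u'$ are at least $-7\ell$. In the next two cases we take $\kappa$ outside the exceptional set of Lemma \ref{lem:block} and show that $\|X\|\geq e^{\ell/2}$ in some factor. By (\ref{hk}) and (\ref{reduce}), this implies (i).

\emph{Case 2: $s\leq-50n$ or $t>50n$.} The omitted factors do not affect the upper left entry, because $u^+$ comes before all the turning times and $u^-$ comes after them. Moreover $u+u'\geq18\ell$. By (\ref{cont}), $|X_{11}|\geq e^\ell$.

From now on $-50n<s$ and $t\leq50n$, so that $X$ equals (\ref{shape}).

\emph{Case 3: the sums $q_{a-1}+q_b$ are different in the two factors.} They differ by at least $2$. So in one factor $|s+t-(q_{a-1}+q_b)n|\geq n$, and there $|u'-u|\geq(1-O(\eta))\ell$. By (\ref{cont}), one of the off-diagonal entries of $X$ has modulus at least $e^{\ell/2}$.

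\emph{Case 4: the sums are equal.} By (\ref{sums}), $a=1$ and $b=3$ in both factors. In particular $s\leq n$ and $11n<t\leq17n$, which gives the inequalities for $t_0$ in (ii). By (\ref{hol}),
\begin{equation*}
X=a(\sigma(12n,t))\big(\Psi_L(T^{t_0+6n}\kappa)+O(e^{-\ell})\big)a(\sigma(s,0)).
\end{equation*}
Let $k'$ be the element of $\cK$ preceding $k$, and put $H=H_{k'+1}\cdots H_{k-1}$. The elements
\begin{equation*}
P=H(T^mx)\,a(\sigma(12n,t)),\qquad P'=a(\sigma(s,0))\,H(x)^{-1}
\end{equation*}
of $G$ do not depend on $\kappa$. The gaps of $\cK$ tend to infinity, so $\|h_{k'}^{\pm1}\|_{C^1}\leq L$ for large $m$, by (\ref{hk}). Formula (\ref{return}) now holds with
\begin{equation*}
A=h_{k'}(T^mz,\cdot)\,P,\qquad A'=P'\,h_{k'}(z,\cdot)^{-1}.
\end{equation*}
Here the error in (\ref{reduce}) has been absorbed, using $\|A\|\,\|A'\|\leq e^{60\ell}$. If $\|P\|,\|P'\|\leq L^4$, we have (ii).

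Otherwise $\|P\|\,\|P'\|>L^4$ in one factor. In that factor, the singular value decompositions give unit vectors $e,e'$, independent of $\kappa$, such that
\begin{equation*}
\|PZP'\|\geq\|P\|\,\|P'\|\,|\langle Ze,e'\rangle|\qquad\text{for every matrix }Z.
\end{equation*}
The linear function $\langle Ze,e'\rangle$ has a coefficient of modulus at least $1/2$. By Lemma \ref{lem:key}(3), outside a set of $\kappa$ of measure $CL^{-c}$ we get $\|g^{[m]}\|\geq cL^{-2}L^4L^{-1}$. This is (i).

Finally, if $m=12n$ and $\psi^0_k(z)=1$, we are in Case 4 with $s=0$ and $t=12n$. By Proposition \ref{prop:events}(5), every $H_j$ with $j<k$ equals $I$ at $x$ and at $T^mx$. So $A=A'=I$.
\end{proof}

\begin{theorem}\label{thm:pair}
The map $F$ is exponentially mixing.
\end{theorem}

\begin{proof}
A Lipschitz function on $M$ is the sum of a Lipschitz function of $x$ and a Lipschitz function with zero mean on each fibre. Functions of different kinds are uncorrelated, and Lemma \ref{lem:mix} deals with the first kind. So let $\varphi,\varphi'$ have zero mean on each fibre and Lipschitz norm at most $1$. Since $L\geq e^{\varepsilon m/10^4}$, it suffices to prove
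\begin{equation}\label{goal}
\iint\varphi(z,\kappa,y)\,\varphi'\big(T^mz,T^m\kappa,g^{[m]}(z,\kappa)y\big)\,dy\,d\kappa=O(L^{-c})
\end{equation}
uniformly for the points $z$ of Proposition \ref{prop:dich}. In case (i) this follows from (\ref{decay}).

In case (ii), by (\ref{lip}), we may drop the error term of (\ref{return}) at the cost $L^Ce^{-\ell}$. The integral then becomes $\int\Theta(\kappa,T^{t_0+6n}\kappa,T^m\kappa)\,d\kappa$, where
\begin{equation*}
\Theta(\kappa,\kappa',\kappa'')=\int\varphi(z,\kappa,y)\,\varphi'\big(T^mz,\kappa'',A(\kappa'')\Psi_L(\kappa')A'(\kappa)y\big)\,dy .
\end{equation*}
We have $\|\Theta\|_{\Lip}\leq L^C$, and the three times are at least $5n$ apart. By Lemma \ref{lem:mix} we may make the three variables independent at the cost $L^C\Lambda^{-5n/2}$. We choose $\varepsilon$ so that this is $O(1/L)$.

Now fix $\kappa,\kappa'',y$. Put $y'=A'(\kappa)y$ and $f=\varphi'(T^mz,\kappa'',A(\kappa'')\,\cdot\,)$. The function $f$ has zero mean on $Y$, $|f|\leq1$, and $\|f\|_{\Lip}\leq CL^{10}$. Since $\Psi$ has law $\rho$, Theorem \ref{thm:exact} gives
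\begin{equation*}
\int f(\Psi(\kappa')y')\,d\kappa'=0 .
\end{equation*}
By Lemma \ref{lem:key} and (\ref{lip}), replacing $\Psi$ by $\Psi_L$ changes this integral by at most $C/L+CL^{10}L^3L^{-20}$. This proves (\ref{goal}).
\end{proof}

We turn to triple correlations. Fix a real smooth function $\varphi\neq0$ of zero mean on $Y$, and put
\begin{equation*}
\Xi(g)=\int\varphi(y)\varphi(gy)\,dy .
\end{equation*}
The function $\Xi$ is bounded and continuous, $\Xi(I)>0$, and $\rho$ has full support. So $\Xi\circ\Psi$, which is a function of $\kappa_1$, is not zero almost everywhere. Its mean is zero by Theorem \ref{thm:exact}. Hence there is a real trigonometric polynomial $\chi(\kappa)$ of zero mean, depending only on $\kappa_1$, such that
\begin{equation*}
c_0:=\int\chi(\kappa)\,\Xi(\Psi(\kappa))\,d\kappa>0.
\end{equation*}
We regard $\varphi$ and $\chi$ as functions on $M$.

\begin{theorem}\label{thm:triple}
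For all large $k\in\cK$ and $N=6n_k$,
\begin{equation*}
\int\varphi\cdot\chi\circ F^N\cdot\varphi\circ F^{2N}\,d\mu\geq\frac{c_0}{10}\,n_k^{-32}.
\end{equation*}
\end{theorem}

\begin{proof}
The integral equals $\int\mathcal I(z)\,dz$, where
\begin{equation*}
\mathcal I(z)=\int\chi(T^{6n}\kappa)\,\Xi\big(g^{[12n]}(z,\kappa)\big)\,d\kappa .
\end{equation*}
Apply Proposition \ref{prop:dich} with $m=12n$. If $\psi^0_k(z)=1$, then
\begin{equation}\label{closed}
g^{[12n]}(z,\kappa)=\Psi_L(T^{6n}\kappa)+O(e^{-\ell}),
\end{equation}
and so $\mathcal I(z)=c_0+O(1/L)$. By (\ref{meas}), these points contribute at least $c_0n^{-32}/8$.

We show that the other points contribute an exponentially small amount. This is clear for the exceptional set, and in case (i) it follows from (\ref{decay}). In case (ii) we now have $t_0\neq0$. As in the previous proof, we drop the error term and use Lemma \ref{lem:mix} to replace the variables at the times $0$ and $12n$ by independent ones. This costs $O(1/L)$. After integrating these two variables we are left with
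\begin{equation*}
\int\chi(T^{6n}\kappa)\,\Theta'(T^{t_0+6n}\kappa)\,d\kappa ,
\end{equation*}
where $\Theta'$, like $\Psi_L$, depends only on the first coordinate. The vector $(1,0)$ is not an eigenvector of $T^{t_0}$, so the first coordinates of $T^{6n}\kappa$ and $T^{t_0+6n}\kappa$ are independent. Since $\int\chi=0$, the integral vanishes.
\end{proof}

Theorems \ref{thm:pair} and \ref{thm:triple} together give Theorem A.

\begin{proof}
(of Theorem B) The assertion for $q=1,2$ follows from Theorem \ref{thm:pair} and Proposition \ref{prop:hit}.

For $q=3$ let $k\in\cK$, $N=6n_k$ and $r=e^{-\sqrt N}$. Fix a unit lattice cube of positive $\tilde\rho$-measure, and let $I_0$ be its interval. Let $\Sigma\subset M^3$ be the set of triples
\begin{equation*}
\big((z,\kappa,y),(z',\kappa',y'),(z'',\kappa'',y'')\big)\quad\text{with}\quad\kappa_1'\in I_0,\quad y''=\Psi(\kappa')y .
\end{equation*}
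By the dyadic construction of $w$, we can cut $I_0$ into $O(r^{-12})$ intervals of length at most $r$, on each of which $\Psi$ varies by $O(r)$. The coordinates other than $\kappa'_1$ and $y''$ range over a compact manifold of dimension $35$. So the $r$-neighbourhood of $\Sigma$ is covered by $O(r^{-47})$ products of three balls of radius $r/2$.

By (\ref{closed}), (\ref{meas}) and Lemma \ref{lem:key}(2), the triple $(\bx,F^N\bx,F^{2N}\bx)$ is within $O(L^{-20})=o(r)$ of $\Sigma$ for $\bx$ in a set of measure at least $cN^{-32}$. Hence one of these products contains the triple with probability at least $cN^{-32}r^{47}=r^{47+o(1)}$. Let $\mathbf y^{(k)}$ be its centre, and apply Proposition \ref{prop:hit} with $D=47=3d-1$.
\end{proof}

\begin{remark}
Finite smoothness enters in Proposition \ref{prop:conv}. The perturbation of level $k$ has size about $e^{-2\lambda n_{k-1}}$, and it depends on about $Rn_k$ iterates of the base map. So its first $\nu$ derivatives are small only if $\lambda$ is large compared with $\nu$.
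\end{remark}

\section{Appendix}

\begin{proof}
(of Proposition \ref{prop:small}) Suppose that $i\omega_1$ and $i\omega_2$ are both real. Let $\pi$ be the corresponding cuspidal representation. We use the following standard properties of its Rankin--Selberg $L$-function (see \cite{GJ,J} and \cite[Chapter 5]{IK}). The completed function is
\begin{equation*}
\mathcal L(s)=\mathsf N^{s/2}\prod_{j=1}^8(2\pi)^{-s}\Gamma(s+\mu_j)\cdot L(s,\pi\times\tilde\pi),
\end{equation*}
where the $\mu_j$ are $0,0,0,0,\pm i\omega_1,\pm i\omega_2$. It has simple poles at $0$ and $1$, and $s(1-s)\mathcal L(s)$ is entire of order one. It satisfies $\mathcal L(s)=\pm\mathcal L(1-s)$, and its zeros lie in $0\leq\Re s\leq1$.

At each of the two Steinberg primes the local factor is $\zeta_v(s)\zeta_v(s+1)$ and the conductor exponent is $2$. Therefore
\begin{equation*}
\mathsf N=125^4\cdot5^2\cdot11^2,\qquad\log\mathsf N<28 .
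\end{equation*}
Moreover $-L'/L(s,\pi\times\tilde\pi)=\sum c(n)n^{-s}$ with $c(n)\geq0$.

We use a test function of the kind introduced for discriminant bounds (\cite{Od,P}):
\begin{equation*}
f(x)=\frac{e^{-x^2/10}}{\cosh(x/2)},\qquad\hat f(s)=\int_\R f(x)e^{(s-1/2)x}\,dx=\hat f(1-s).
\end{equation*}
On the lines $\Re s=0$ and $\Re s=1$, the real part of $\hat f$ is the Fourier transform of a Gaussian, so it is positive. By the minimum principle $\Re\hat f\geq0$ in the whole strip. Also $\hat f(1)=\sqrt{10\pi}$.

Integrating $\hat f\,\mathcal L'/\mathcal L$ along the lines $\Re s=2$ and $\Re s=-1$ gives Weil's explicit formula
\begin{multline*}
\sum_{\mathcal L(s)=0}\hat f(s)+2\sum_n\frac{c(n)}{\sqrt n}f(\log n)\\
=2\hat f(1)+\log\mathsf N-16(\gamma_E+\log8\pi)+\sum_{j=1}^8\int_0^\infty\frac{1-f(x)e^{-\mu_jx}}{\sinh(x/2)}\,dx,
\end{multline*}
where $\gamma_E$ is Euler's constant. The left side has nonnegative real part. The $\mu_j$ are real and symmetric about $0$, so $\sum_je^{-\mu_jx}\geq8$. Hence the last sum is at most
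\begin{align*}
8\int_0^\infty\frac{1-f(x)}{\sinh(x/2)}\,dx&=16\log2+16\int_0^\infty\frac{1-e^{-x^2/10}}{\sinh x}\,dx\\
&\leq16\log2+\frac85\int_0^\infty\frac{x^2\,dx}{\sinh x}=16\log2+\frac{28}5\zeta(3).
\end{align*}
We obtain
\begin{equation*}
\log\mathsf N\geq16(\gamma_E+\log4\pi)-2\sqrt{10\pi}-\frac{28}5\zeta(3)>49.7-11.3-6.8>31,
\end{equation*}
which contradicts $\log\mathsf N<28$.
\end{proof}

\end{document}
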